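\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{model}[theorem]{Model}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\IG}{\operatorname{IG}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\capa}{\operatorname{cap}}

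\begin{document}

\begin{center}
{\LARGE Sharpness of the phase transition of the\\[2mm]
vertex-reinforced jump process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the vertex-reinforced jump process on $\Z^d$, $d\ge3$, is
exponentially localized at every weight below its recurrence/transience
threshold. At all these weights it is a mixture of positive recurrent Markov
chains, and the $H^{2|2}$ model has no intermediate phase. The proof combines
a sharp threshold for hitting probabilities, a Simon--Lieb inequality for the
range of the walk, and a growth estimate for the set of vertices that the
reinforcement has tied to the starting point.\footnote{\emph{MSC2020 subject
classification:} primary 60K35, 60K37; secondary 82B44.}
\end{abstract}

\section{Introduction and results}

Let $G=(V,E)$ be a connected locally finite graph, possibly with parallel
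edges, and attach a weight $W_e>0$ to each edge. The vertex-reinforced jump
process (VRJP) is the continuous-time walk $(Y_t)$ which, when at $i$, crosses
the edge $e=\{i,j\}$ at rate
\begin{equation}
W_eL_j(t),\qquad\text{where}\quad L_j(t)=1+\int_0^t1_{\{Y_s=j\}}\,ds .
\end{equation}
It goes back to Werner and to Davis and Volkov \cite{DV}. Sabot and Tarr\`es
\cite{ST} showed that it is a random walk in a random environment. The law of
the environment is a marginal of Zirnbauer's $H^{2|2}$ model \cite{Z}, a toy
model for the Anderson transition.

On $\Z^d$ with a constant weight $W$, the environment decays exponentially for
small $W$ \cite{DS,ST,ACK}. For $d\ge3$ and large $W$ the walk is transient
\cite{DSZ,ST}. Disertori, Merkl and Rolles \cite{DMR} proved that slowly
decaying long-range weights produce transience in every dimension. In $d=2$,
polynomial decay for all $W$ was proved in \cite{S,KP}, and Wang and Zeng
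\cite{WZ} recently improved it to exponential decay. For $d\ge3$, the zero-one
law of Sabot and Zeng \cite{SZ} and the monotonicity theorem of Poudevigne
\cite{P} give a critical weight $W_c\in(0,\infty)$: the VRJP is recurrent for
$W<W_c$ and transient for $W>W_c$.

These results leave room for an interval of weights below $W_c$ in which the
walk is recurrent without being exponentially localized. Berger, Legrand,
Poudevigne and Sabot \cite[Section 2.4]{BLPS} state the expectation that no
such interval exists. We prove this.

We call a finite connected weighted graph a \emph{network}. The environment of
the VRJP started at a vertex $\rho$ of a network is $\psi=(e^{u_i})_{i\in V}$,
where $u_\rho=0$ and $u$ has the law
\begin{equation}\label{eq:nu}
\nu_\rho(du)=e^{-\sum_{e=\{i,j\}}W_e(\cosh(u_i-u_j)-1)}
\sqrt{\sum_T\prod_{e\in T}c_e}\;\prod_{i\ne\rho}\frac{e^{-u_i}du_i}{\sqrt{2\pi}} .
\end{equation}
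Here $T$ runs over spanning trees, and $c_e=W_e\psi_i\psi_j$ are the random
conductances. We write $\E_\rho$ for the expectation and call $\rho$ the root.
If proportional environments are identified, then $\nu_x=\psi_x\nu_\rho$.

\subsection{Results on the recurrent phase}

\begin{model}[Nearest-neighbor lattice with wired boundary]\label{model}
All edges of $\Z^d$ carry the same weight $W>0$. The network $G_N$ is obtained
by contracting the complement of $\Lambda_N=\{-N,\dots,N\}^d$ to one vertex
$\rho$. We set
\[
\theta_N(W)=\E^{G_N}_\rho\big[\sqrt{\psi_0}\,\big].
\]
\end{model}

By \cite[Theorem 1 and Proposition 3]{SZ}, the variables $\psi_0$ for different
$N$ can be coupled as a martingale $\psi_0^{(N)}$. Its limit is a.s.\ zero if
the VRJP is recurrent and a.s.\ positive if it is transient. Thus recurrence is
equivalent to $\theta_N(W)\to0$.

\begin{theorem}[Sharpness of the phase transition]\label{thm:main}
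Consider Model \ref{model} with $d\ge3$.
\begin{enumerate}
\item For every $W<W_c$ there are $c,C>0$ such that $\theta_N(W)\le Ce^{-cN}$
for all $N$.
\item There is $c>0$ such that $\theta_N(W)\ge cN^{-d}$ for all $W\ge W_c$ and
$N\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Localization and positive recurrence]\label{cor}
Let $d\ge3$ and $W<W_c$.
\begin{enumerate}
\item There are $c,C>0$ such that $\E_0^{G_N}[e^{u_x/2}]\le Ce^{-c\|x\|_\infty}$
for all $N$ and $x\in\Lambda_N$.
\item Almost surely, $\limsup_N N^{-1}\log\psi_0^{(N)}<0$.
\item The discrete-time process associated with the VRJP on $\Z^d$ is a mixture
of positive recurrent Markov chains.
\end{enumerate}
\end{corollary}

\paragraph*{Discussion}
To our knowledge, exponential decay in $d\ge3$ was previously established only
for small $W$. Theorem \ref{thm:main} is the analogue of the theorem of
Menshikov \cite{M} and Aizenman and Barsky \cite{AB} for percolation, and of
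the theorem of Junk and Lacoin \cite{JL} for directed polymers. The percolation
proofs also give a mean-field lower bound on the order parameter. No such bound
can be expected for the VRJP on general graphs, since on regular trees its
transition has infinite order \cite{PW}. Our proof takes a different route.
It gives no estimate on the localization length. It needs weights that are
bounded away from zero, so it covers neither long-range weights nor the
edge-reinforced random walk.

\subsection{Bounds on the environment}

We argue by contradiction. A finite-size criterion shows that a failure of
Theorem \ref{thm:main}(1) leads to the following situation.

\begin{assumption}[Intermediate phase]\label{ass}
There are $0<W_0<W_1$ and $c>0$ such that $\theta_N(W_0)\ge cN^{-d}$ for all
$N\ge1$, and $\theta_N(W_1)\to0$.
\end{assumption}

Most of the paper is devoted to the next statement.

\begin{theorem}[Subpolynomial bounds on the environment]\label{thm:env}
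Under Assumption \ref{ass}, let $W=W_1$. For all $p\in\R$ and $\delta>0$ there
is $C$ such that
\[
\E_\rho^{G_N}[\psi_x^{\,p}]\le CN^\delta\qquad\text{for all }N\ge1,\ x\in\Lambda_N.
\]
\end{theorem}

For $d\ge3$, these bounds make the random network such a good conductor that
$\psi_0^{(N)}$ is bounded in $L^2$. This contradicts $\theta_N(W_1)\to0$, so
the assumption never holds.

\paragraph*{Strategy of proof}
We measure time by $\log L_0$. Theorem \ref{thm:env} amounts to saying that the
walk with weight $W_1$ leaves $\Lambda_N$ in time $o(\log N)$, except with
superpolynomially small probability. The reinforcement ties a growing set $A$
of vertices to the origin. We measure $A$ by a capacity: the probability that
an independent walk with the \emph{smaller} weight $W_0$, started at the
boundary, hits $A$ before a suitable random time. This capacity is initially at
least $cN^{-d}$. We show that in a fixed amount of time it is multiplied by a
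constant $K$, where $K$ can be taken arbitrarily large.

The factor $K$ comes from a sharp threshold. In the recurrent phase, raising
the weight from $W_0$ to $W_1$ multiplies the hitting rate between any two
distant sets by a large factor. The sets may have any shape, so we need no
information on the geometry of the range.

Several ingredients have precedents. Lemma \ref{le:cut} is in the spirit of
Simon and Lieb \cite{Si,Li}. Lemma \ref{le:join} is an analogue of the gluing
inequality proposed for percolation by Kozma and Nitzan \cite{KN}. A
differential inequality for the mean effective conductance is the main tool of
\cite{WZ}, where the use of this quantity is credited to Poudevigne; the first
two estimates of Lemma \ref{le:energy} are closely related to it. Section
\ref{se:edge} uses Poudevigne's two-vertex coordinates \cite{P}. The proof of
Lemma \ref{le:lsi} is an instance of stochastic localization, see \cite{CE}.
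Deriving a sharp threshold from hypercontractivity or a logarithmic Sobolev
inequality follows the ideas of \cite{T,FS}.

\paragraph*{How this paper is organized}
Section \ref{se:main} sets up the hitting probabilities and deduces the main
results from Theorem \ref{thm:env}. Section \ref{se:env} proves Theorem
\ref{thm:env} from the sharp threshold, Theorem \ref{thm:threshold}. The latter
is proved in Section \ref{se:weights}, which does not use Section \ref{se:env}.
The constants $c_1,\dots,c_4$ are fixed once introduced, while $c$ and $C$ may
change from line to line.

\section{Proof of the main results}\label{se:main}

\subsection{Hitting probabilities}

We use three known facts, valid on every network. We write $W_{ij}$ for the
total weight of the edges between $i$ and $j$.

\begin{fact}[Mixture representation {\cite[Theorem 2]{ST}}]\label{fa:mix}
Let $\psi$ have law $\nu_v$. Given $\psi$, start at $v$ the Markov process that
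jumps from $i$ along $e=\{i,j\}$ at rate $\frac12W_e\psi_j/\psi_i$, and let
$\ell_i$ be its occupation times. This process is a time change of the VRJP,
with $L_i^2=1+\ell_i$.
\end{fact}

As a function of $\psi$, the likelihood of a trajectory from $v$ to $x$ is
proportional to
$(\psi_x/\psi_v)\exp(-\frac12\sum_{i,j}\ell_iW_{ij}\psi_j/\psi_i)$.
Multiplying by \eqref{eq:nu} gives the \emph{Markov property}. Given the past
at a finite stopping time at which the walk is at $x$, the field
$(\psi_i/L_i)_i$ has the law $\nu_x$ for the weights
\[
W_e^L=W_eL_iL_j\ge W_e .
\]
The future is a VRJP with weights $W^L$, whose local times multiply the present
ones. In particular,
\begin{equation}\label{eq:post}
\E[\psi_y/\psi_x\mid\text{past}]=L_y/L_x .
\end{equation}
A superscript $L$ always refers to the weights $W^L$.

Put $\beta_i=\sum_jW_{ij}\psi_j/\psi_i$. For $I\subsetneq V$ let
$H_I=(\beta_i\delta_{ij}-W_{ij})_{i,j\in I}$. This matrix is positive definite,
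and $H_I^{-1}(x,y)$ is the sum of $\prod W/\prod\beta$ over the paths from $x$
to $y$ in $I$.

\begin{fact}[Elimination of vertices {\cite[Theorem 3]{STZ}, \cite[Lemma 5]{SZ}}]
\label{fa:elim}
Let $\rho\notin I$. The law of $\beta_I$ under $\nu_\rho$ depends only on
$(W_{ij})_{i,j\in I}$ and $(\sum_{j\notin I}W_{ij})_{i\in I}$. Given $\beta_I$,
the field $\psi_{I^c}$ has the law $\nu_\rho$ for the reduced weights
\[
\check W_{xy}=W_{xy}+W_{xI}H_I^{-1}W_{Iy},\qquad x\ne y\in I^c,
\]
and $\psi_I=H_I^{-1}W_{II^c}\psi_{I^c}$.
\end{fact}

The reduced weights describe the trace of the VRJP on $I^c$, see \cite{DMR2}.

\begin{fact}[Monotonicity {\cite[Theorems 5 and 6]{P}}]\label{fa:mono}
Let $f$ be convex and $X_i\ge0$. Then $\E_\rho[f(\sum_iX_i\psi_i)]$ does not
increase when weights are increased, edges are added, or vertices are
contracted.
\end{fact}

On two vertices joined by the weight $w$, the non-root value $\psi$ has the
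inverse Gaussian law $\IG(w)$. That is, $\log\psi$ has the density
$e^{-y/2}\varphi_w(y)$, where
\[
\varphi_w(y)=\sqrt{w/2\pi}\;e^{-w(\cosh y-1)} .
\]
This law satisfies
\begin{equation}\label{eq:IG}
\E[\psi F(\psi)]=\E[F(1/\psi)],\qquad \E[\psi^2]=1+\frac1w,\qquad
\E[e^{-t\psi}]=e^{w-\sqrt{w^2+2tw}} .
\end{equation}
For $q\in\N$, the moment $\E[\psi^{q+1}]=\E[\psi^{-q}]$ is a polynomial of
degree $q$ in $1/w$. We set
\begin{equation}\label{eq:g}
g(w)=\E\big[\sqrt\psi\,\big]
=\sqrt{\frac{2w}\pi}\int_0^\infty\frac{e^{-wv}\,dv}{\sqrt{v(v+2)}} .
\end{equation}
Then $g\le1$, and $g(w)\le C_\alpha w^{(1-\alpha)/2}$ for $\alpha\in(0,1)$.
By \eqref{eq:g}, $g(w)/w$ is a product of two Laplace transforms. Computing the
convolution gives
\begin{equation}\label{eq:m}
g(w)=\int_1^\infty we^{-(S-1)w}m(S)\,dS,\qquad
m(S)=\frac1\pi\int_0^1\frac{dt}{\sqrt{t(1-t)(1+(S-1)t/2)}} .
\end{equation}
The function $m$ decreases from $1$ to $0$, so $g$ is increasing. The function
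$\sqrt S\,m(S)$ is increasing.

Let $A,B\subset V$ be disjoint and nonempty. Eliminate $I=(A\cup B)^c$ and
define
\[
w=w(A,B)=\sum_{x\in A,\,y\in B}\check W_{xy},\qquad
\Gamma(A,B)=\E[w],\qquad \theta(A,B)=\E[g(w)] .
\]
If $A$ and $B$ are contracted to vertices $a$ and $b$, then
$\theta(A,B)=\E_b[\sqrt{\psi_a}]$. Thus $\theta_N=\theta(0,\rho)$ in $G_N$.

The \emph{walk from $A$} is the VRJP started at $a$ in the network where only
$A$ is contracted. Let $\sigma_B$ be the value of $L_a$ at its first visit to
$B$, and put
\[
Z_S(A,B)=\PP(\sigma_B>S),\qquad S\ge1 .
\]
With $\psi_a=1$, the effective conductance between $a$ and $B$ is
$\cC(B)=\sum_{y\in B}\check W_{ay}\psi_y$. It has mean $\Gamma(A,B)<\infty$.
Given $\psi$, the variable $\sigma_B^2-1$ is exponential with rate $\cC(B)/2$.
The VRJP on the reduced network stays at $a$ until $L_a=S$ with probability
$e^{-(S-1)w}$. Applying Fact \ref{fa:mix} and \eqref{eq:post} to this event
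gives, for $y\in B$,
\begin{align}
\PP(\sigma_B>S\mid\beta_I)&=\E_a\big[e^{-(S^2-1)\cC(B)/2}\,\big|\,\beta_I\big]
=e^{-(S-1)w},\label{eq:hit}\\
\E_a\big[\psi_y\,e^{-(S^2-1)\cC(B)/2}\big]&=Z_S(A,B)/S .\label{eq:hit2}
\end{align}
By \eqref{eq:m} and \eqref{eq:hit},
\begin{equation}\label{eq:theta}
\theta(A,B)=\E[m(\sigma_B)] .
\end{equation}
If $A\cap B\neq\emptyset$, we set $\sigma_B=1$, $\theta=1$ and $\Gamma=\infty$.
If $B=\emptyset$, we set $\theta=\Gamma=0$.

\begin{lemma}[Basic properties]\label{le:basic}
The quantities $1-Z_S$, $\Gamma$ and $\theta$ are symmetric in $A,B$, and are
nondecreasing and subadditive in each set. They do not decrease when weights
are increased, edges are added, or vertices are contracted. Moreover,
\begin{equation}\label{eq:Z}
Z_{SS'}\le Z_SZ_{S'},\qquad 1-(S-1)\Gamma\le Z_S\le S^{-\Gamma}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:hit}, $Z_S=\E[e^{-(S-1)w}]$ is symmetric. As a hitting
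probability, $1-Z_S$ is monotone and subadditive in $B$. To see monotonicity in
the weights, add an edge of weight $M$ between $a$ and $b$. For $t>1$,
\eqref{eq:IG} and bounded convergence give
\[
e^{(t-1)M}\,\E_b\big[e^{-(t^2-1)M\psi_a/2}\big]
=\E\big[e^{tM+w-\sqrt{(M+w)(t^2M+w)}}\big]
\xrightarrow{M\to\infty}\E\big[e^{-w(t-1)^2/(2t)}\big].
\]
Fact \ref{fa:mono} applies to the left side. Deleting edges, and discarding
vertices that become disconnected, is the limit in which their weights tend
to $0$. All these properties pass to $\theta$ by \eqref{eq:theta}, and to
$\Gamma=\lim_{S\downarrow1}(1-Z_S)/(S-1)$.

The Markov property at the time $L_a=S$, together with monotonicity, gives
$Z_{SS'}\le Z_SZ_{S'}$. Hence $Z_S\le\lim_n(Z_{S^{1/n}})^n=S^{-\Gamma}$. The
remaining bound is $e^{-x}\ge1-x$.
\end{proof}

\subsection{Joining and cutting trajectories}

Let $A^{+r}$ be the set of vertices within graph distance $r$ of $A$.

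\begin{lemma}[Joining]\label{le:join}
\mbox{}
\begin{enumerate}
\item Let $M\ge1$. If $\Gamma(A',B)\ge M$ and $\Gamma(y,A)\ge M$ for all
$y\in A'$, then $\Gamma(A,B)\ge M/72$.
\item If all edges have weight at least $W_0$, then
$\theta(A^{+1},B)\le c_1\theta(A,B)$ with $c_1=c_1(W_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M>0$ be such that $\Gamma(y,A)\ge M$ for all $y\in A'$, and put
$z=2^{1/M}-1$. Run the walk from $B$ until it first visits $A'$, say at $y$.
Continue until $L_y$ has been multiplied by $1+z$. By the Markov property and
Lemma \ref{le:basic}, the walk visits $A$ during this second phase with
conditional probability at least $1-(1+z)^{-M}=\frac12$. By \eqref{eq:post},
the local time at $B$ is multiplied in this phase by a factor with mean $1+z$.
This factor is at least $1$, so it exceeds $1+4z$ with probability at most
$\frac14$. Therefore
\begin{equation}\label{eq:join}
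\PP\big(\sigma_A\le(1+4z)\sigma_{A'}\mid\sigma_{A'}\big)\ge\tfrac14 .
\end{equation}
In (1) we have $z\le1/M\le1$, and $\sigma_{A'}\le1+z$ with probability at least
$\frac12$. Hence $9z\,\Gamma(A,B)\ge\PP(\sigma_A\le1+9z)\ge\frac18$.
For (2), take $A'=A^{+1}$ and $M=W_0$. Then use \eqref{eq:theta},
\eqref{eq:join} and $m(tS)\ge m(S)/\sqrt t$ for $t\ge1$.
\end{proof}

The next lemma cuts a trajectory at the first visit to a set. Only the vertices
actually visited are contracted, and this is essential in Section
\ref{se:growth}.

\begin{lemma}[Simon--Lieb inequality for the range]\label{le:cut}
Assume that all edges have weight at least $W_0$. Let $b\in V$ and
$A\subseteq\Sigma\subseteq V\setminus\{b\}$. Let $\cR_\Sigma$ be the set of
vertices visited by the walk from $b$ strictly before it hits $\Sigma$. Then,
with $c_2=c_2(W_0)$,
\[
\theta(A,b)\le c_2\,\E\big[m(\sigma_\Sigma)\,\theta(A,\cR_\Sigma)\big].
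\]
\end{lemma}

\begin{proof}
Eliminate $I=V\setminus(\Sigma\cup\{b\})$. Put $w=w(b,\Sigma)$, and write
$\check W_{by}=w\eta_y$ for $y\in\Sigma$, so that $\sum_y\eta_y=1$. For
$t\ge1$, let $\Phi(t)$ be the value of $\theta(A,b)$ in the reduced network
after all weights at $b$ have been multiplied by $t$. It is a function of
$\beta_I$, and $\theta(A,b)=\E[\Phi(1)]$.

We claim that $\Phi(t)/g(tw)$ is nondecreasing. Root this network at the
contracted set $A$ and eliminate $b$ as well. By Fact \ref{fa:elim},
$\psi_b=\xi\sum_y\eta_y\psi_y$ with $\xi\sim\IG(tw)$. Given $\xi$, the weights
on $\Sigma$ are increased by $s\eta_x\eta_y$, where $s=tw\xi$. By Fact
\ref{fa:mono}, $\Phi(t)=\E[\sqrt\xi\,\phi(s)]$ for a nondecreasing function
$\phi$ that does not depend on $t$. Under the law weighted by
$\sqrt\xi/g(tw)$, the variable $s$ has density proportional to
$s^{-1}\exp(-s/2-t^2w^2/(2s))$. This law increases stochastically with $t$,
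which proves the claim.

Write $\sigma=\sigma_\Sigma$. Given $\beta_I$, the variable $(\sigma-1)w$ is
standard exponential, by \eqref{eq:hit}. If it lies in $[1,2]$, then
$\Phi(\sigma)\ge g(1)\Phi(1)/g(w)$ and $m(\sigma)\ge m(1+2/w)$. Since
$\sqrt S\,m(S)$ is increasing, \eqref{eq:m} gives
\[
g(w)\le m(1+2/w)\int_0^\infty e^{-x}\max\{1,\sqrt{2/x}\}\,dx .
\]
Consequently $\theta(A,b)\le C\,\E[m(\sigma)\Phi(\sigma)]$.

At the hitting time of $\Sigma$, we have $L_b=\sigma$ and $L=1$ on $\Sigma$.
Passing to the weights $W^L$ and the field $\psi/L$ replaces $\beta_i$ by
$L_i^2\beta_i$, and hence $\check W_{xy}$ by $L_xL_y\check W_{xy}$. The walk is
outside $I$ at this time. By the Markov property and Fact \ref{fa:elim}, the
conditional mean of $\Phi(\sigma)$ given the past is therefore
$\theta^L(A,b)$. Finally, $W^L$ differs from $W$ only on edges inside
$\cR_\Sigma^{+1}$. Thus
\[
\theta^L(A,b)\le\theta^L(A,\cR_\Sigma^{+1})=\theta(A,\cR_\Sigma^{+1})
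\le c_1\theta(A,\cR_\Sigma).\qedhere
\]
\end{proof}

Apply the lemma in $G_N$ with $b=0$, $A=\{\rho\}$ and $\Sigma$ the complement
of $\Lambda_r$. By subadditivity and translation invariance, for $W\ge W_0$ and
$1\le r\le N$,
\begin{equation}\label{eq:finite}
\theta_N\le c_2\,\theta_r\,\theta(\Lambda_r,\rho)
\le c_2|\Lambda_r|\,\theta_r\,\theta_{N-r}.
\end{equation}
So $\theta_N$ decays exponentially as soon as $c_2|\Lambda_r|\theta_r<1$ for
one $r\ge1$.

\subsection{Sharpness proof given bounds on the environment}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $W_0=W_c$ in \eqref{eq:finite}. If $c_2|\Lambda_r|\theta_r(W_c)<1$ for some
$r$, then by continuity the same holds at some $W>W_c$. This contradicts
transience. Together with monotonicity in $W$, this proves (2).

Suppose that (1) fails at some $W_0<W_c$, and take $W_1\in(W_0,W_c)$. By
\eqref{eq:finite}, Assumption \ref{ass} holds. Let $W=W_1$. In $G_N$, with
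$w=w(0,\rho)$, we have $H_{\Lambda_N}^{-1}(0,0)=\psi_0/w$. By \eqref{eq:IG},
\[
v_N:=\E\big[H_{\Lambda_N}^{-1}(0,0)\big]=\E[1/w]=\E_\rho^{G_N}[\psi_0^2]-1 .
\]
By Fact \ref{fa:elim}, both $v_N$ and $v_{2N}$ can be computed in $G_{2N}$.
For the conductances $c_e$ of $G_{2N}$, let $\mathsf g_n$ be the Green function
of the weighted Laplacian with zero boundary values outside $\Lambda_n$. Then
$H_{\Lambda_n}^{-1}(0,0)=\psi_0^2\,\mathsf g_n(0,0)$ for $n\le2N$. By the
maximum principle,
\[
\mathsf g_{2N}(0,0)-\mathsf g_N(0,0)\le t:=\max_{y\notin\Lambda_N}\mathsf g_{2N}(0,y),
\]
and the set $\{\mathsf g_{2N}(0,\cdot)\ge t\}$ is connected and contains $0$.
Hence $f=\min\{1,\mathsf g_{2N}(0,\cdot)/t\}$ equals $1$ at no fewer than $N$
vertices. The Sobolev inequality
$\sum_e(\nabla_ef)^2\ge c\|f\|_{2d/(d-2)}^2$ on $\Z^d$ yields
\[
\frac1t=\frac1t\sum_ec_e\nabla_ef\,\nabla_e\mathsf g_{2N}(0,\cdot)
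\ge\sum_ec_e(\nabla_ef)^2\ge cN^{1/3}\min_x\psi_x^2 .
\]
By H\"older's inequality and Theorem \ref{thm:env}, for a large fixed $p$,
\[
v_{2N}-v_N\le CN^{-1/3}\,\E[\psi_0^4]^{1/2}\Big(\sum_x\E[\psi_x^{-p}]\Big)^{2/p}
\le CN^{-1/6}.
\]
Thus $v_N$ is bounded along powers of $2$. Since
$1=\E[\psi_0]\le\theta_N^{2/3}(1+v_N)^{1/3}$, this contradicts
$\theta_N(W_1)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
To hit $x\neq0$, the walk from $0$ must leave $\Lambda_{\|x\|_\infty-1}$. By
\eqref{eq:theta}, $\E_0[e^{u_x/2}]=\theta(0,x)\le\theta_{\|x\|_\infty-1}$,
which gives (1). Part (2) follows from Markov's inequality and the
Borel--Cantelli lemma. By \cite[Theorem 1]{SZ} and its construction, the
discrete-time process on $\Z^d$ is a random walk in the conductances
$W\psi_i\psi_j$, where $\psi$ is an a.s.\ limit of fields with the laws
$\nu_0^{G_N}$. By (1) and Fatou's lemma, $\sum_x\sqrt{\psi_x}<\infty$ a.s.
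The conductances are therefore summable, which gives (3).
\end{proof}

\section{Bounding the environment}\label{se:env}

From now on we fix $0<W_0<W_1$ with $\theta_N(W_1)\to0$. We indicate a constant
weight by a superscript. The following theorem is proved in Section
\ref{se:weights}.

\begin{theorem}[Sharp threshold]\label{thm:threshold}
For every $\eps>0$ there is $r(\eps)$ with the following property. For all $N$
and all vertex sets $A,B$ of $G_N$ at distance at least $r(\eps)$ with
$\rho\in A\cup B$,
\[
\theta^{W_0}(A,B)\le\eps\,\Gamma^{W_1}(A,B).
\]
\end{theorem}

By \eqref{eq:theta} and \eqref{eq:Z}, $1-2^{-\Gamma}\le\theta/m(2)$. Hence also
\begin{equation}\label{eq:gamma}
\gamma(r):=\Gamma^{W_1}\big(0,\{x:\|x\|_1\ge r\}\big)\longrightarrow0
\qquad(r\to\infty).
\end{equation}

\subsection{Growth of the capacity}\label{se:growth}

We work in $G_N$ with $N\in4\N$. Run the walk with weight $W_0$ from $\rho$
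until $L_\rho$ reaches an independent random level $\mathsf S$ with
$\PP(\mathsf S>S)=m(S)$. Let $\cR$ be its range. By \eqref{eq:theta},
\[
\capa(A):=\PP(\cR\cap A\ne\emptyset)=\theta^{W_0}(A,\rho).
\]
For $x\in\Lambda_{3N/4}$ we have $\capa(x)\le\theta_{N/4}(W_0)$.

\begin{lemma}[Growth]\label{le:growth}
For all $K\ge1$ and $z\in(0,1]$ there is $n_0$ such that the following holds.
Let $N\ge n_0$ and $A\subseteq\Lambda_{N/2}$ with
\[
n_0\,\theta_{N/4}(W_0)\le\capa(A)\le1/K .
\]
Let $\cA\supseteq A$ be the range of the walk from $A$ with weight $W_1$, run
until its local time at $A$ equals $1+z$. Then
$\PP\big(\capa(\cA)\ge K\capa(A)\big)\ge\frac13$.
\end{lemma}

\begin{proof}
Take $\cA$ and $\cR$ independent. Put $U=\capa(A)$ and, for a vertex set $F$,
\[
q(F)=\theta^{W_0}(A,F),\qquad p(F)=\PP(\cA\cap F\ne\emptyset),\qquad
\zeta(F)=-\log(1-p(F)).
\]
By \eqref{eq:Z}, $\zeta(F)\ge\frac z2\Gamma^{W_1}(A,F)$. Let
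$\eps=1/(64Kc_2)$, $r_1=r(\eps z/2)$ and $\Sigma_1=A^{+r_1}$. Theorem
\ref{thm:threshold} gives
\begin{equation}\label{eq:qzeta}
q(F)\le\eps\,\zeta(F)\qquad\text{if }\rho\in F\text{ and }F\cap\Sigma_1=\emptyset .
\end{equation}
In this proof, $\cR_\Sigma$ is the part of $\cR$ visited strictly before
$\Sigma$, or all of $\cR$ if $\Sigma$ is not hit. For
$A\subseteq\Sigma\subseteq\Lambda_N$, Lemma \ref{le:cut} reads
\begin{equation}\label{eq:cut}
U\le c_2\,\E\big[q(\cR_\Sigma);\ \cR\cap\Sigma\ne\emptyset\big].
\end{equation}
Let $\cR_1=\cR_{\Sigma_1}$, and consider the events
\[
\cH=\{p(\cR_1)\ge\tfrac12\},\qquad \cF=\cH^c\cap\{\cR\cap\Sigma_1\ne\emptyset\}.
\]
They do not depend on $\cA$. We distinguish three cases.

\medskip\noindent\emph{Case 1: $\PP(\cH)\ge4KU$.}
The variable $\PP(\cH,\ \cR_1\cap\cA\ne\emptyset\mid\cA)$ is at most
$\PP(\cH)$ and has mean at least $\PP(\cH)/2$. With probability at least
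$\frac13$ it is therefore at least $\PP(\cH)/4\ge KU$. It is a lower bound for
$\capa(\cA)$.

\medskip\noindent\emph{Case 2: $\PP(\cH)<4KU$ and $c_2\E[q(\cR_1);\cF]\le U/2$.}
If $\rho\in\cA$, then $\capa(\cA)=1\ge KU$. Otherwise we apply \eqref{eq:cut},
conditionally on $\cA$, with $\Sigma=\Sigma_1\cup\cA$.

Order $\cR_1$ by first visits. Then $\cR_\Sigma$ is an initial segment of
$\cR_1$ that avoids $\cA$. Condition on the trajectory generating $\cR$. If
$\zeta(\cR_\Sigma)>t$, then $\cA$ avoids the shortest initial segment with
$\zeta>t$, and this has probability at most $e^{-t}$. Hence, by
\eqref{eq:qzeta},
\[
\E\big[q(\cR_\Sigma);\ \cH,\ \rho\notin\cA\big]\le\eps\,\PP(\cH)\le4K\eps U .
\]
On $\cH^c$ we have $q(\cR_\Sigma)\le q(\cR_1)\le\eps$. Split \eqref{eq:cut}
according to the events $\cH$, $\cH^c\cap\{\cR\cap\cA\ne\emptyset\}$ and $\cF$.
By Markov's inequality, with probability at least $\frac34$ either
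$\rho\in\cA$ or
\[
U\le16c_2K\eps U+c_2\eps\capa(\cA)+\frac U2=\frac{3U}4+\frac{\capa(\cA)}{64K}.
\]
In both cases $\capa(\cA)\ge KU$.

\medskip\noindent\emph{Case 3: $c_2\E[q(\cR_1);\cF]>U/2$.}
We show that the relevant contacts between $\cA$ and $\cR$ are local, and then
use a second moment bound. By Lemma \ref{le:join}(2),
$\PP(\cF)\le\capa(\Sigma_1)\le C_1U$ with $C_1=c_1^{r_1}$. Put
\[
\eps'=\frac1{8c_2C_1},\qquad r_2=r(\eps'z/2),\qquad F=\cR_1\cap A^{+r_2}.
\]
On $\cF$, Theorem \ref{thm:threshold} gives $q(\cR_1\setminus F)\le\eps'$.

On $\cF$ we also have $|F|\le n_1$, for a constant $n_1$ independent of $A$
and $N$. Indeed, suppose that $F$ contains $k$ points at mutual distances
larger than $2r_2$. Then there are $k$ disjoint paths of length at most $r_2$
from $F$ to $A$. Deleting all other edges shows that
$\Gamma^{W_1}(A,F)\ge k\,c(r_2)$ with $c(r_2)>0$. On the other hand,
$\Gamma^{W_1}(A,F)\le2\zeta(F)/z\le2/z$.

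Apply Theorem \ref{thm:threshold} to $A\cup\{\rho\}$ and $F$. For large $N$,
\eqref{eq:gamma} gives, on $\cF$,
\[
q(F)\le\frac{\eps z}2\Big(\Gamma^{W_1}(A,F)+n_1\gamma(N/4)\Big)
\le2\eps\,p(F)+\eps' .
\]
By subadditivity of $q$, we obtain
$U/(2c_2)\le2\eps\,\E[p(F);\cF]+2\eps'C_1U$. So the variable
\[
Y=\PP(\cF,\ F\cap\cA\ne\emptyset\mid\cA)\le\capa(\cA)
\]
has mean $\E[Y]=\E[p(F);\cF]\ge U/(8c_2\eps)=8KU$.

Choose $r_3>r_2$ with $2n_1\gamma(r_3)\le C_1^{-2}$. Let $F_1,F_2$ be
deterministic subsets of $A^{+r_2}\setminus A$, each with at most $n_1$ points,
at distance larger than $2r_3+1$. We claim that
\begin{equation}\label{eq:neg}
\PP(\cA\text{ meets }F_1\text{ and }F_2)\le p(F_1)p(F_2)+C_1^{-2}.
\end{equation}
Keep only the edges inside $F_1^{+r_3}$ or inside $F_2^{+r_3}$. By Fact
\ref{fa:elim}, $w(A,F_1\cup F_2)$ becomes a sum of two independent variables.
Hence $1-p(F_1\cup F_2)\le Z^{(1)}Z^{(2)}$, where $Z^{(k)}$ is
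$Z_{1+z}(A,F_k)$ computed in $F_k^{+r_3}$. The walk from $F_k$ is not affected
by the deletion until it reaches distance $r_3$ from $F_k$. By \eqref{eq:Z},
this happens before its local time at $F_k$ equals $2$ with probability at most
$n_1\gamma(r_3)$. Thus $Z^{(k)}\le1-p(F_k)+n_1\gamma(r_3)$, and \eqref{eq:neg}
follows by inclusion--exclusion.

Express $Y^2$ using two independent copies of $\cR$. Either \eqref{eq:neg}
applies, or the second copy hits the $(2r_3+1)$-neighborhood of the set $F$ of
the first. For large $n_0$ this gives
\[
\operatorname{Var}Y\le C_1^{-2}\PP(\cF)^2
+\PP(\cF)\,n_1(4r_3+3)^d\,\theta_{N/4}(W_0)\le2U^2 .
\]
By Chebyshev's inequality, $Y\ge4KU$ with probability at least $\frac78$.
\end{proof}

\subsection{Vertices tied to the origin}

Lemma \ref{le:growth} treats the source $A$ as contracted. To iterate it along
a single walk from $0$, fix $M\ge1$ and define
\[
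A(L)=\{y:\ \Gamma^L(0,y)\ge M\}.
\]
This set contains $0$ and increases with time. By Lemma \ref{le:join}(1), it
can take the place of a contracted source. The next lemma shows that it reaches
every set which the walk hits at a large rate. We normalize $\psi_0=1$. The
conductances belonging to $W^L$ and the field $L_0\psi/L$ are $L_0^2c_e$. So,
at stopping times at which the walk is at $0$,
\begin{equation}\label{eq:GammaL}
\Gamma^L(0,F)=L_0^2\;\E[\cC(F)\mid\text{past}].
\end{equation}

\begin{lemma}[Tying a vertex]\label{le:tie}
There are absolute constants $c_3,c_4>0$ such that the following holds on every
network. Let $\Gamma(0,T)\ge M/72$, and run the walk from $0$ until
$L_0=\sqrt{40M}$. Then $\PP(A(L)\cap T=\emptyset)\le c_3e^{-c_4M}$.
\end{lemma}

\begin{proof}
We may assume $0\notin T$. Consider the successive excursions from $0$ that
hit $T$. Let $y_n$ be the first point of $T$ in the $n$-th one, let $S_n$ be
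the value of $L_0$ during it, and put $F_n=\{y_1,\dots,y_n\}$. By the Markov
property and Lemma \ref{le:basic}, the increments of $\log S_n$ are
conditionally dominated by exponential variables with rate $M/72$. For
$k=\lceil M/200\rceil$ this gives $\PP(S_k>2)\le Ce^{-cM}$.

Let $\Xi_0=1$, and let $\Xi_n$ be the value of $Z_2^L(0,F_n)$ at the end of the
$n$-th such excursion. By \eqref{eq:hit}, $\Xi_n$ is the conditional mean of
$\exp(-\frac32S_n^2\cC(F_n))$ at that time. At the earlier time of arrival at
$y_n$, the conditional mean of the same variable is $\frac12Z_2^L(0,F_n)$, by
\eqref{eq:hit2}. This is at most $\frac12\Xi_{n-1}$, by Lemma \ref{le:basic}.
Hence $\E[\Xi_k]\le2^{-k}$, and
\[
\PP\big(S_k\le2,\ \cC(F_k)\le k/20\big)\le e^{3k/10}2^{-k}\le e^{-k/3}.
\]
Now condition on the past at the time $L_0=\sqrt{40M}$. Outside an event of
probability $Ce^{-cM}$, we have $S_k\le2$, and $\cC(F_k)>k/20$ has conditional
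probability at least $\frac12$. Then \eqref{eq:GammaL} gives
$\Gamma^L(0,F_k)\ge kM$. By subadditivity, some $y_n$ lies in $A(L)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:env}}

Fix $\delta>0$ and $p\ge1$. Put $S=\sqrt{40M}$ and $\eps_M=20c_3e^{-c_4M}$, and
choose $M\ge1$ so large that
\[
2\sqrt{\eps_M}\le S^{-p/\delta}\qquad\text{and}\qquad M/72\ge p/\delta .
\]
Let $z=1/(10M)$ and $K=40S^{4d/\delta}$, and take $n_0$ from Lemma
\ref{le:growth}.

For every large $R\in\N$ there is $N\in[4R,R^3]$ of the form $4^jR$ with
\begin{equation}\label{eq:reg}
\theta_{N/4}(W_0)\le4^{2d}\,\theta_N(W_0).
\end{equation}
Otherwise $\theta_{R^3}(W_0)\le(R^2/4)^{-2d}$, contrary to Assumption
\ref{ass}. Fix such an $N$. We run the walk with weight $W_1$ from $0$ in $G_N$
and follow the set $A=A(L)$.

\medskip\noindent\emph{The initial set.}
Choose $r$, independently of $N$, with $c_24^{2d}n_0\theta_r(W_0)\le1$. By
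\eqref{eq:finite} and \eqref{eq:reg},
$\capa(\Lambda_r)\ge n_0\theta_{N/4}(W_0)$. For
$y\in\Lambda_r\setminus\{0\}$, the resistance $1/\cC(y)$ is at most
$\sum_e1/c_e$ along a fixed path from $0$ to $y$. By \eqref{eq:moments} below,
all its moments are bounded uniformly in $N$. By \eqref{eq:GammaL} and Jensen's
inequality, at the time $L_0=N^\delta$ we have, for all $q\ge1$,
\[
\PP(y\notin A)\le(MN^{-2\delta})^q\,\E[\cC(y)^{-q}].
\]
So for large $N$ we have $A\supseteq\Lambda_r$ at this time, with probability
at least $1-N^{-p}$.

\medskip\noindent\emph{One step.}
Call $A$ \emph{final} if $A\not\subseteq\Lambda_{N/2}$ or $\capa(A)>1/K$.
Condition on a past for which the walk is at $0$ and $A\supseteq\Lambda_r$ is
not final. Let $A'$ be the set obtained after $L_0$ has been multiplied by $S$.
We claim that
\begin{equation}\label{eq:step}
\PP\big(\capa(A')<K\capa(A)/40\big)\le\eps_M .
\end{equation}
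Let $T$ be the union of $k=\lceil1/(K\capa(A))\rceil\le2/(K\capa(A))$
independent copies of $\cR$, independent of everything else. By Lemma
\ref{le:growth}, the range $\cA$ meets $T$ with probability at least
$\frac13(1-e^{-1})>\frac15$. So, with probability at least $\frac1{10}$,
\[
\tfrac1{10}\le\PP(\cA\cap T\ne\emptyset\mid T)\le z\,\Gamma^{W_1}(A,T).
\]
Call such a set $T$ good. For good $T$ we have $\Gamma^L(A,T)\ge M$, so
$\Gamma^L(0,T)\ge M/72$ by Lemma \ref{le:join}(1). Lemma \ref{le:tie}, applied
to the weights $W^L$, gives
\[
\PP(T\text{ is good},\ A'\cap T=\emptyset)\le\eps_M/20 .
\]
On the event in \eqref{eq:step}, we have
$\PP(A'\cap T\ne\emptyset\mid A')\le k\capa(A')\le\frac1{20}$. Given such an
$A'$, the set $T$ is good and misses $A'$ with probability at least
$\frac1{20}$. This proves \eqref{eq:step}.

\medskip\noindent\emph{Iteration.}
Perform $n=\lceil\delta\log N/\log S\rceil$ steps, stopping if $A$ becomes
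final. The capacity never decreases, and it starts from at least
$\theta_N(W_0)\ge cN^{-d}$. Moreover, $(K/40)^{n/2}\ge N^{2d}$. If $A$ does not
become final, the event in \eqref{eq:step} must therefore occur in at least
$n/2$ steps. This has probability at most $(2\sqrt{\eps_M})^n\le N^{-p}$.

If $A$ is final, then $\Gamma^L(0,\Lambda_{N/2}^c)\ge M/72$. This is clear when
$A\not\subseteq\Lambda_{N/2}$. Otherwise $\theta^{W_0}(A,\rho)>1/K$, so Theorem
\ref{thm:threshold} gives $\Gamma^{W_1}(A,\rho)\ge M$ for large $N$, and Lemma
\ref{le:join}(1) applies. By \eqref{eq:Z}, the walk then leaves $\Lambda_{N/2}$
before $L_0$ gains another factor $N^\delta$, except with probability
$N^{-p}$.

\medskip\noindent\emph{Conclusion.}
We have shown that $Z_{SN^{3\delta}}(0,\Lambda_{N/2}^c)\le3N^{-p}$. Since
$4R\le N\le R^3$, for all large $R$ we get
\[
Z_{R^{10\delta}}(0,\Lambda_R^c)\le R^{-p}.
\]
Given $q\in\N$, take $p\ge10\delta q+1$. Submultiplicativity in \eqref{eq:Z}
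yields $\E[\sigma_{\Lambda_R^c}^q]\le CR^{10\delta q}$. Now let $N$ be
arbitrary and $x\in\Lambda_N$. Since $\Lambda_N\subseteq x+\Lambda_{2N}$,
\eqref{eq:hit} gives $\E[w(x,\rho)^{-q}]\le CN^{10\delta q}$. Conditionally on
$w(x,\rho)$, the variable $\psi_x$ is inverse Gaussian. Hence
\[
\E_\rho[\psi_x^{q+1}]=\E_\rho[\psi_x^{-q}]\le CN^{10\delta q}.
\]
As $q$ and $\delta$ are arbitrary, the theorem follows.\qed

\section{Increasing the weights}\label{se:weights}

It remains to prove Theorem \ref{thm:threshold}. We show that one Dirichlet
form bounds both the derivative in $W$ from below and the entropy from above.
We then apply these two bounds to an auxiliary effective conductance that is
concave in $\psi$.

\subsection{The environment along one edge}\label{se:edge}

Consider a network with root $\rho$ and an edge $e=\{i,j\}$ not containing
$\rho$. Eliminate all vertices except $i,j,\rho$. Let $\omega\ge W_e$ be the
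reduced weight between $i$ and $j$, and let $\eta_i,\eta_j$ be the reduced
weights to $\rho$. Put
\begin{gather*}
\eta=\eta_i+\eta_j,\qquad \lambda=\eta_i/\eta,\qquad
\tilde\eta=\eta_i\eta_j/\eta,\qquad
\bar\psi=\lambda\psi_i+(1-\lambda)\psi_j,\\
y=y_e=u_i-u_j,\qquad \mu(y)=\lambda e^{y/2}+(1-\lambda)e^{-y/2},\qquad
\kappa=\omega+\tilde\eta/\bar\psi .
\end{gather*}
Then
\begin{equation}\label{eq:coord}
\psi_i=\bar\psi\,e^{y/2}/\mu(y),\qquad \psi_j=\bar\psi\,e^{-y/2}/\mu(y).
\end{equation}
In \eqref{eq:nu} for the reduced triangle, the sum over trees equals
$\eta\bar\psi\kappa\,\psi_i\psi_j$. The exponent equals
$-\eta(\cosh\log\bar\psi-1)-\kappa(\cosh y-1)$, and
$du_i\,du_j=dy\,d\log\bar\psi$. Thus $\bar\psi$ has the conditional law
$\IG(\eta)$. Let $\cG_e$ be generated by $\bar\psi$ and the eliminated
$\beta$'s. Then
\begin{equation}\label{eq:fibre}
\text{given $\cG_e$, the variable $y$ has the density }\mu(y)\varphi_\kappa(y).
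\end{equation}
If $j=\rho$, eliminate all vertices except $i$ and $\rho$. Then
\eqref{eq:coord} and \eqref{eq:fibre} hold with $\lambda=0$, $\bar\psi=1$ and
$\kappa=\omega$. The case $i=\rho$ is symmetric.

The law of the variables generating $\cG_e$ does not depend on $W_e$, and $W_e$
enters $\kappa$ additively. If $W_e\ge W_0$, then $\kappa\ge W_0$, and
\eqref{eq:fibre} gives
\begin{equation}\label{eq:moments}
\E_\rho\big[e^{q|y|}\mid\cG_e\big]\le C(q,W_0),\qquad
\nu_\rho(|y|\le1\mid\cG_e)\ge c(W_0)>0 .
\end{equation}

Let $\partial_y$ be the derivative with the data of $\cG_e$ held fixed, and put
$D_e=\kappa^{-1}\partial_y$. The function $x\mapsto\partial_yu_x$ vanishes at
$\rho$, drops by $1$ from $i$ to $j$, and is harmonic off $\{i,j\}$ for the
conductances $(c_{e'})$. Harmonicity at $\rho\notin e$ is the statement
$\partial_y\bar\psi=0$. The effective conductance between $i$ and $j$ is
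$\kappa\psi_i\psi_j$. By symmetry of the Green function,
\begin{equation}\label{eq:current}
W_e\,D_eu_x\ \text{ is the current from $i$ to $j$ through $e$ in the unit
current from $x$ to $\rho$.}
\end{equation}

Below, a function of $(\psi_x)_{x\ne\rho}$ is called smooth if it is $C^2$ and
it and its first two derivatives are bounded by $Ce^{C|u|}$. We write $F''$ for
the Hessian in $\psi$.

\begin{lemma}[Derivative in a weight]\label{le:heat}
If $F$ is smooth and concave and $W_e\ge W_0$, then
\[
\frac{\partial}{\partial W_e}\E_\rho[F]\ge c(W_0)\,
\E_\rho\bigg[\frac{|F''(D_e\psi,D_e\psi)|}{\cosh y_e}\bigg].
\]
\end{lemma}

\begin{proof}
The conditional mean of $F$ given $\cG_e$ is
$v(\kappa)=\int\mu F\varphi_\kappa\,dy$. By \eqref{eq:coord} and Fact
\ref{fa:elim}, $\mu$ and all $\mu\psi_x$ are linear combinations of
$e^{\pm y/2}$. This gives the first of the identities
\[
(\partial_y^2-\tfrac14)(\mu F)=\mu F''(\partial_y\psi,\partial_y\psi),\qquad
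(\partial_y^2-\tfrac14)\varphi_\kappa
=\kappa^2(\partial_\kappa^2-2\partial_\kappa)\varphi_\kappa ,
\]
and the second is a direct computation. Integration by parts yields
$v''-2v'=\kappa^{-2}\int\mu F''(\partial_y\psi,\partial_y\psi)\varphi_\kappa\,dy$.
Since $v'$ is bounded as $\kappa\to\infty$,
\[
v'(\kappa)=\int_\R\mu\,|F''(\partial_y\psi,\partial_y\psi)|
\int_0^\infty\frac{e^{-2t}\varphi_{\kappa+t}(y)}{(\kappa+t)^2}\,dt\,dy .
\]
Restricting to $t\le1/\cosh y$ bounds the inner integral from below by
$c\,\varphi_\kappa(y)/(\kappa^2\cosh y)$. Fatou's lemma, applied to the
nonnegative difference quotients of $v$, completes the proof.
\end{proof}

\subsection{A logarithmic Sobolev inequality}

We keep the normalization $\psi_\rho=1$, so that $\E_v[F]=\E_\rho[\psi_vF]$.
Let $\Ent_v(F)=\E_v[F\log F]-\E_v[F]\log\E_v[F]$.

\begin{lemma}[Logarithmic Sobolev inequality]\label{le:lsi}
On every network, for every vertex $v$ and every smooth $f$,
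\[
\Ent_v(f^2)\le32\sum_e(1+W_e)\,\E_v\bigg[\frac{(D_ef)^2}{\cosh y_e}\bigg].
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $f$ is bounded above and away from zero. Run
the process of Fact \ref{fa:mix} from $v$, and let $q(t)$ be the conditional
mean of $f^2$ given the past. Since $\ell_x/\ell_\rho\to\psi_x^2$, this
martingale converges to $f^2$. When the walk is at $i$, it equals $q_i$, where
$q_x=q_x(L)$ is the mean of $f^2$ if $\psi/L$ has the law $\nu_x$ for $W^L$.
The averaged jump rate along $e=\{i,j\}$ is $W_eL_j/(2L_i)$. Using
$q_j\log(q_j/q_i)-q_j+q_i\le(q_j-q_i)^2/q_i$, we obtain
\begin{equation}\label{eq:ent}
\Ent_v(f^2)\le\sum_{e=(i,j)}\E\int\frac{W_eL_j}{2L_i}\,
\frac{(q_j-q_i)^2}{q_i}\,d\ell_i ,
\end{equation}
where the sum is over oriented edges.

Apply Section \ref{se:edge} to $W^L$ and the field $L_\rho\psi/L$. The
conductances change only by a common factor, so the vector field $\partial_y$
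is unchanged. With $r=\psi_i/\psi_j$, the new parameters are
$e^{\tilde y}=rL_j/L_i$ and $\tilde\kappa=L_iL_j\kappa$. By \eqref{eq:coord}
and \eqref{eq:fibre}, the two laws defining $q_i$ and $q_j$ agree on $\cG_e$.
Under them, $\tilde y$ has the conditional densities
$e^{\tilde y/2}\varphi_{\tilde\kappa}$ and
$e^{-\tilde y/2}\varphi_{\tilde\kappa}$, respectively. The difference of these
densities is $-T'$, where
\[
0\le T(y)=\int_{|y|}^\infty\frac{\sinh s}{\cosh(s/2)}\,\varphi_{\tilde\kappa}(s)\,ds
\le\frac{\varphi_{\tilde\kappa}(y)}{\tilde\kappa\cosh(y/2)}
=\frac{2e^{y/2}\varphi_{\tilde\kappa}(y)}{\tilde\kappa(1+e^y)} .
\]
Integrate by parts and use the Cauchy--Schwarz inequality. When the walk is at
$i$, this gives
\[
\frac{(q_j-q_i)^2}{q_i}\le16\,
\E\bigg[\frac{(D_ef)^2}{L_j^2(L_i+rL_j)^2}\,\bigg|\,\text{past}\bigg].
\]
So the term $(i,j)$ in \eqref{eq:ent} is at most
$8W_e\E_v[(D_ef)^2J_{ij}]$, where
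\[
J_{ij}=\E\bigg[\int\frac{d\ell_i}{L_iL_j(L_i+rL_j)^2}\,\bigg|\,\psi\bigg].
\]
Since $d\ell_i=2L_i\,dL_i$, we have
$J_{ij}\le2\int_1^\infty(L+r)^{-2}dL\le2/r$.

For a second bound, estimate the integrand by $L_j^{-1}(1+rL_j)^{-2}\le1$.
Given $\psi$, the walk jumps from $i$ along $e$ at rate $W_e/(2r)$. So the mean
time spent at $i$ before the first visit to $j$ is at most $2r/W_e$. After that
visit, the mean time at $i$ per unit of time at $j$ is $r^2$, because $\psi^2$
is a reversible measure. Hence
\[
J_{ij}\le\frac{2r}{W_e}+2r^2\int_1^\infty\frac{dL}{(1+rL)^2}\le\frac{2r}{W_e}+2r .
\]
Together, $J_{ij}\le2(1+1/W_e)e^{-|y_e|}\le2(1+1/W_e)/\cosh y_e$. Summing over
both orientations proves the lemma.
\end{proof}

\subsection{Energy estimates}

Let $A,B$ be as in Theorem \ref{thm:threshold}, nonempty and at distance at
least $2$. We regard them as subsets of $\Z^d$, with $\rho$ standing for
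$\Lambda_N^c$. Then $I=(A\cup B)^c$ is finite. We write $\theta$ and $\Gamma$
for $\theta^W(A,B)$ and $\Gamma^W(A,B)$ as functions of $W\in[W_0,W_1]$. A
prime on a function of $W$ denotes its derivative. Constants do not depend on
$A$, $B$ or $W$.

Let $\psi$ be the environment with $A\cup B$ contracted to the root. By Fact
\ref{fa:elim}, $\psi=\psi^A+\psi^B$. Here $\psi^B$ equals $1$ on $B$, $0$ on
$A$, and $H_I^{-1}W_{IB}\mathbf 1$ on $I$, and $\psi^A$ is defined
symmetrically. The function $h=\psi^B/\psi$ is harmonic on $I$ for the
conductances $W\psi_i\psi_j$, and its total current is $w=w(A,B)$. For lattice
edges $e=\{i,j\}$ meeting $I$, put
\[
s_e=\frac{\psi_i\psi_j}{\psi_i+\psi_j},\qquad
\xi_e=(\psi_i+\psi_j)(\nabla_eh)^2,\qquad
\cE_k=\sum_es_e^k\,\xi_e,\qquad \Delta=\Delta(W)=\E[\cE_3].
\]
The energy of $h$ equals its total current, so $w=W\cE_1$.

\begin{lemma}[Energies and derivatives]\label{le:energy}
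For $W\in[W_0,W_1]$,
\begin{gather}
\E[\cE_k]\le C\Delta\quad(k=0,1,2),\label{eq:E1}\\
\int_{W_0}^W\Delta(t)\,dt\le C\,\Gamma(W),\label{eq:E2}\\
\theta'\ge c\,\E\big[w^{-3/2}\cE_3;\ w\le1\big],\qquad
\theta'\ge c\,\theta\log(1/\theta).\label{eq:E3}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{eq:E1} it suffices to treat $k=0$. The gradient $\nabla_eh$ is
$\cG_e$-measurable. More precisely, suppose $e\subseteq I$, and let $\pi_x$ be
the fraction of $\eta_x$ that comes from $B$. Solving for $h$ in the reduced
network gives
\[
h_i-h_j=\frac{(\pi_i-\pi_j)\,\tilde\eta}{\omega\bar\psi+\tilde\eta},
\]
to be read as $0$ if $\tilde\eta=0$. If $j\in A\cup B$, then $h_i$ is the
fraction of the reduced weight at $i$ that comes from $B$. By \eqref{eq:coord}
and \eqref{eq:moments},
\[
\E[\xi_e\mid\cG_e]=2\bar\psi\,(\nabla_eh)^2,\qquad
\E[s_e^3\xi_e\mid\cG_e]\ge c\,\bar\psi^4(\nabla_eh)^2 .
\]
If $j\in A\cup B$, then $\bar\psi=1$ and nothing more is needed. Otherwise let
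$\chi(t)=(\omega t+\tilde\eta)^{-2}$. For $t\ge1$ we have
$\chi(1/t)\le t^4\chi(t)$. Conditionally on the eliminated $\beta$'s, the
symmetry in \eqref{eq:IG} gives
\[
\E[\bar\psi\chi(\bar\psi)]
=\E\big[\bar\psi\chi(\bar\psi)+\chi(1/\bar\psi);\ \bar\psi\ge1\big]
\le2\,\E[\bar\psi^4\chi(\bar\psi)].
\]
This proves \eqref{eq:E1}.

Next contract $A$ and $B$ separately to $a$ and $b$. Join them by an extra edge
of fixed weight $M\ge0$, and take $b$ as the root. The environment is then
$\hat\psi=\psi^B+\hat\psi_a\psi^A$, where $\hat\psi_a\sim\IG(M+w)$ given
$\beta_I$. The potential $\psi^B/\hat\psi$ carries the current
$\hat\psi_aW\psi_i\psi_j\nabla_eh$ through $e$, and its total current is
$\hat\psi_a(M+w)$. By \eqref{eq:current},
\[
\mathcal D:=\sum_e\frac{(D_e\log\hat\psi_a)^2}{\cosh\hat y_e}
=\frac1{(M+w)^2}\sum_e\frac{(\psi_i\psi_j\nabla_eh)^2}{\cosh\hat y_e},
\]
where the sums are over lattice edges and $\hat y_e=\nabla_e\log\hat\psi$. Note
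that $s_e^3\xi_e=(\psi_i\psi_j\nabla_eh)^2/(2+2\cosh y_e)$. The event
$\frac12\le\hat\psi_a\le2$ has conditional probability at least
$c\min\{1,\sqrt{M+w}\}$. On it, $\mathcal D\ge c\,\cE_3/(M+w)^2$.

For $M\ge1$, apply Lemma \ref{le:heat} to $F=-\hat\psi_a^2$, whose mean is
$-1-\E[1/(M+w)]$. We get
\[
c\int_{W_0}^W\E^t\bigg[\frac{\cE_3}{(M+w)^2}\bigg]dt
\le\frac1M-\E^W\bigg[\frac1{M+w}\bigg]\le\frac{\Gamma(W)}{M^2}.
\]
Multiplying by $M^2$ and letting $M\to\infty$ proves \eqref{eq:E2}.

For $M=0$, Lemma \ref{le:heat} with $F=\hat\psi_a^{1/2}$ gives
$\theta'\ge c\,\E[\hat\psi_a^{1/2}\mathcal D]$. This implies the first bound in
\eqref{eq:E3}. For the second, apply Lemma \ref{le:lsi} to
$f=\hat\psi_a^{1/4}$. Since $\varphi_w$ is even,
$\E[\hat\psi_a^{1/2}\log\hat\psi_a]=0$, and so
$\Ent_b(f^2)=\theta\log(1/\theta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threshold}}

Put $W_t=(1-t)W_0+tW_1$. We prove that
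\begin{equation}\label{eq:two}
\theta(W_0)\le C\,\Gamma(W_{1/2})\qquad\text{and}\qquad
\Gamma(W_{1/2})\le C\delta^{1/4}\,\Gamma(W_1).
\end{equation}
The second bound will hold for any $\delta\in(0,\frac12)$ once the distance
between $A$ and $B$ is large, with $C$ independent of $\delta$. The theorem
follows from the two bounds.

\medskip\noindent\emph{The first bound.}
By the second inequality in \eqref{eq:E3}, there is $c_*>0$ such that
$\theta(W_0)\le\theta(W)^{1+c_*}$ for all $W\ge W_{1/4}$. Let $\alpha\in(0,1)$.
The integral of $\theta'\theta^{\alpha-1}$ over $[W_0,W_1]$ is at most
$1/\alpha$. Together with \eqref{eq:E2}, this provides a point
$W\in[W_{1/4},W_{1/2}]$ at which
\[
\theta'\le C_\alpha\theta^{1-\alpha}\qquad\text{and}\qquad
\Delta\le C\,\Gamma(W_{1/2}).
\]
By H\"older's inequality, $\cE_1\le\cE_0^{2/3}\cE_3^{1/3}$, and hence
$\sqrt w\le C\cE_0^{2/3}(w^{-3/2}\cE_3)^{1/3}$. So \eqref{eq:E1} and
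\eqref{eq:E3} give $\E[\sqrt w;\,w\le1]\le C(\Delta^2\theta')^{1/3}$. At the
chosen point, the bounds on $g$ and Jensen's inequality yield
\[
\theta\le\PP(w>1)+C_\alpha\E[\sqrt w;\,w\le1]^{1-\alpha}
\le\Gamma(W_{1/2})
+C_\alpha\big(\Gamma(W_{1/2})^2\,\theta^{1-\alpha}\big)^{(1-\alpha)/3}.
\]
Thus $\Gamma(W_{1/2})\ge c_\alpha\theta(W)^{\tau}$ with
$\tau=\frac{3-(1-\alpha)^2}{2(1-\alpha)}\ge1$. For small $\alpha$ we have
$\tau\le1+c_*$, and the first bound follows.

\medskip\noindent\emph{A concave conductance.}
Define
\[
Q(\psi)=\min\Big\{\sum_{e=\{i,j\}}(\psi_i+\psi_j)(\nabla_ef)^2:\
f|_A=0,\ f|_B=1\Big\},\qquad \bar Q(W)=\E[Q].
\]
Let $\tilde h$ be the minimizer, and put
$\tilde\xi_e=(\psi_i+\psi_j)(\nabla_e\tilde h)^2$. Testing with $h$ gives
$\bar Q\le\E[\cE_0]\le C\Delta$. The function $Q$ is smooth, and it is concave
as a minimum of affine functions. Differentiating the equation for $\tilde h$
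in a direction $\dot\psi$ gives
\[
Q''(\dot\psi,\dot\psi)=-2\sum_{e=\{i,j\}}(\psi_i+\psi_j)
\big(\nabla_e\partial_{\dot\psi}\tilde h\big)^2 .
\]
The factor $\psi_i+\psi_j$ turns $\E$ into $\E_i+\E_j$. So Lemmas \ref{le:heat}
and \ref{le:lsi} combine to
\begin{equation}\label{eq:Qprime}
\bar Q'\ge c\sum_e\sum_{v\in e}\Ent_v\big((\nabla_e\tilde h)^2\big)\ge0 .
\end{equation}
In particular $\bar Q$ is nondecreasing, and \eqref{eq:E2} gives
\begin{equation}\label{eq:Qbound}
\bar Q(W_{3/4})\le C\int_{W_{3/4}}^{W_1}\Delta(t)\,dt\le C\,\Gamma(W_1).
\end{equation}

\medskip\noindent\emph{Events that carry the current.}
Let
\[
\cO_e=\big\{\delta\le s_e\le1/\delta,\quad\max(h_i,h_j)\ge\delta,\quad
\min(h_i,h_j)\le1-\delta\big\}.
\]
The edges on which $h<\delta$ at both ends contribute to $\cE_1$ at most
$\sum_e\psi_i\psi_j\nabla_eh\,\nabla_e\min(h,\delta)=\delta\cE_1$. The same
holds for $1-h$. Therefore
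\begin{equation}\label{eq:off}
\E\sum_es_e\xi_e1_{\cO_e^c}\le\E\big[\delta\cE_0+\delta^2\cE_3+2\delta\cE_1\big]
\le C\delta\Delta .
\end{equation}
By the Cauchy--Schwarz inequality, it follows that
$\E\sum_es_e^2\xi_e1_{\cO_e^c}\le C\delta^{1/2}\Delta$. Since $h$ is harmonic
and has the same boundary values as $\tilde h$,
\[
\cE_1=\sum_e\psi_i\psi_j\nabla_eh\,\nabla_e\tilde h
\le\sum_e\big(s_e^2\xi_e\big)^{1/2}\,\tilde\xi_e^{\,1/2}.
\]
Split the sum according to $\cO_e$ and use the Cauchy--Schwarz inequality again.
With \eqref{eq:E1} and $\bar Q\le C\Delta$, we get
\begin{equation}\label{eq:pair}
\Gamma\le C\Big(\Delta\;\E\sum_e\tilde\xi_e1_{\cO_e}\Big)^{1/2}+C\delta^{1/4}\Delta .
\end{equation}

\medskip\noindent\emph{These events are rare.}
This step uses $\theta_n(W_1)\to0$. Fix $n$. If $A$ and $B$ are far enough
apart, then for each $e$ one of them, say $A$, misses $x+\Lambda_n$ for both
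endpoints $x$ of $e$. On $\cO_e$ we have $\psi^A_x\ge\delta^2$ for an endpoint
$x\in I$, because $\psi_x\ge s_e$. With $I'=(x+\Lambda_n)\setminus B$,
\[
\psi_x^A\le\sum_{y\notin x+\Lambda_n}(H_{I'}^{-1}W)_{xy}\,\psi_y .
\]
Given $\beta_{I'}$, each $\psi_y$ in this sum has mean $1$. By Fact
\ref{fa:elim} and the path expansion, the sum of the coefficients is
stochastically dominated by $\psi_0$ in $G_n$. By Jensen's inequality,
$\E[(\psi_x^A)^{1/2}]\le\theta_n(W)\le\theta_n(W_1)$. Hence
$\PP(\cO_e)\le2\theta_n(W_1)/\delta$.

On $\cO_e$, both endpoints $v$ of $e$ satisfy $\psi_v\le(1+e^{|y_e|})/\delta$.
By \eqref{eq:moments}, $\nu_v(\cO_e)\le C\delta^{-1}\PP(\cO_e)^{1/2}$. Choosing
$n$ large, we conclude that
\[
\nu_v(\cO_e)\le e^{-1/\delta}\qquad\text{for all $e$, $v\in e$ and }W\in[W_0,W_1],
\]
provided that the distance between $A$ and $B$ is large.

\medskip\noindent\emph{The second bound.}
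Apply the entropy inequality
$\E_v[f^2X]\le\Ent_v(f^2)+\E_v[f^2]\log\E_v[e^X]$ with $f=\nabla_e\tilde h$ and
$X=\delta^{-1}1_{\cO_e}$. Here $\E_v[e^X]\le2$. Summing over $e$ and $v\in e$
and using \eqref{eq:Qprime}, we obtain
\[
\E\sum_e\tilde\xi_e1_{\cO_e}\le C\delta\,(\bar Q'+\bar Q)\le C\delta\,(\bar Q'+\Delta).
\]
Thus \eqref{eq:pair} becomes $\Gamma\le C\delta^{1/4}(\bar Q'+\Delta)$.
Integrate this over $[W_{1/2},W_{3/4}]$. Since $\Gamma$ is nondecreasing,
\eqref{eq:E2} and \eqref{eq:Qbound} give the second bound in \eqref{eq:two}.
\qed

\end{document}
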